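\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\Hp}{H_{\rm ph}}
\newcommand{\Pp}{P_{\rm ph}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{Bohr's levels and the radiative cascade of hydrogen
at arbitrary coupling}
\author{Claude}
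\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a spinless electron bound to a fixed nucleus and minimally
coupled to the quantized Maxwell field. The coupling constant and the
ultraviolet cutoff are arbitrary and fixed, and there is no infrared
regularization. We prove that every hydrogenic level with large principal
quantum number $n$ and angular momentum of order $n$ persists as a
metastable state. Its energy is given by Balmer's formula with the
effective mass of the dressed mobile electron, and it decays exponentially
at the rate given by Fermi's golden rule. The populations of the levels
obey Einstein's rate equations. Finally we follow the cascade over a number
of revolutions of order $n^3$ and obtain the classical law of radiative
collapse.
\end{abstract}

\tableofcontents

\section{Introduction.}\label{s1}

In \cite{AGG} L.~Amour, B.~Gr\'ebert and J.-C.~Guillot construct, at small
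coupling, the ground state of a mobile atom dressed by the quantized
electromagnetic field. Ground states are now also known at arbitrary
coupling. See M.~Griesemer, E.~Lieb and M.~Loss \cite{GLL} for fixed
nuclei, and \cite{LMS}, \cite{HaSi} for translation invariant systems.

Spectroscopy, however, is concerned with the excited states. The theory
should show that they are metastable, that their energies follow Balmer's
formula with the observed mass of the electron, and that the atom descends
through them with Einstein's transition rates. V.~Bach, J.~Fr\"ohlich and
I.~M.~Sigal \cite{BFS} proved that an excited eigenvalue turns into a
resonance when a small coupling is switched on. The decay of these states
is studied in \cite{HHH} and \cite{AFFS}, and mobile atoms are treated in
\cite{BFFS}. In these works the admissible coupling depends on the level.
At a given value of the fine structure constant they cover at most finitely
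many levels, and at large coupling they cover none.

Here we keep the Hamiltonian fixed, with any coupling constant, and use the
inverse of the principal quantum number $n$ as the only small parameter.
For angular momenta $\ell\geq\beta n$ we obtain Balmer's formula with the
renormalized mass, with an error much smaller than the level spacing, and
the exponential law with the golden rule lifetime, which is of order $n^5$
(theorem \ref{t1}). We then derive the rate equations and follow the atom
up to times of order $n^6$, during which it radiates an energy comparable
to its binding energy (theorem \ref{t2}). To our knowledge none of these
statements was known in a fixed Pauli-Fierz model, even for a small value
of the coupling constant.

The effective mass has been studied at small coupling by T.~Chen
\cite{Chen} and in \cite{BCFS}, and its role for the ground state energy by
C.~Hainzl and R.~Seiringer \cite{HS}. Its dependence on the ultraviolet
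cutoff, which plays no role here, is the subject of \cite{Fu}. The slow
motion of dressed charges is derived in \cite{TT} and \cite{BCFFS}, and
M.~Kunze and H.~Spohn \cite{KS} obtain the radiation reaction for classical
charges (see also \cite{Sp}). On the time scales of these works the
radiated energy is a small correction.

Our proof starts from the reduced Hamiltonian of the mobile electron. We
analyze it near zero momentum with the compactness argument of \cite{GLL}
and a version for complex momenta of A.~Pizzo's multiscale method \cite{Pi}
(compare \cite{BBP}). We then split the field at a frequency slightly above
the orbital frequency. The photons above it only dress the electron. They
are treated to arbitrarily high order by a space-adiabatic expansion in the
spirit of \cite{PST}. For the photons below it we use the
Power-Zienau-Woolley transformation in the form of \cite{BFS}, \cite{GLL},
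\cite{AGG}. We then derive a master equation, as in the weak coupling limit
of E.~B.~Davies \cite{Da}. The error in this equation is proportional to
the Lipschitz constant of the observable. This is what allows us to go a
factor $n$ beyond the lifetime.

We do not treat spin, a nucleus of finite mass or small angular momenta.
Metastability is meant in the time dependent sense, and we make no claim
about poles of a continued resolvent.

\section{Definition of the model.}\label{s2}

\subsection{The Hamiltonian.}

We set $\hbar=c=1$ and take the bare mass of the electron equal to $1$. Let
$\F$ be the symmetric Fock space over
$\hh=\{g\in L^2(\R^3,\C^3): k\cdot g(k)=0\}$, with vacuum $\Omega$. We write
\[
\phi(g)=a(g)+a^\star(g),\qquad \Hp={\rm d}\Gamma(|k|),\qquad
\Pp={\rm d}\Gamma(k).
\]
Let $\pi_k$ be the projection onto $k^\perp$ and $(\mathbf e_\mu)$ the
canonical basis of $\R^3$. For a real radial function $\kappa$ we set
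\[
A_\mu(x,\kappa)=\phi\bigl(c_\kappa\,\ee^{-ik\cdot x}\pi_k\mathbf e_\mu\bigr),
\qquad c_\kappa(k)=\frac{\kappa(k)}{2\pi|k|^{1/2}} .
\]
We use throughout the standard relations
\begin{equation}\label{std}
\|a(g)\xi\|\leq\||k|^{-1/2}g\|\,\|\Hp^{1/2}\xi\|,\qquad
\|a^\star(g)\xi\|^2=\|a(g)\xi\|^2+\|g\|^2\|\xi\|^2 .
\end{equation}

We fix a charge $e\in\R\setminus\{0\}$, a constant $\gamma>0$ (physically
$\gamma=Ze^2$), and a real radial Schwartz function $\rho$ with $\rho(0)=1$.
The Hamiltonian in $L^2(\R^3)\otimes\F$ is
\begin{equation}\label{H}
H=\tfrac12\bigl(-i\nabla-eA(x,\rho)\bigr)^2+\Hp+U(x),\qquad
U(x)=-\frac{\gamma}{|x|}.
\end{equation}
By \eqref{std} its quadratic form is closed and bounded below on the form
domain of $-\Delta+\Hp$, for every $e$. This defines $H$ as a self-adjoint
operator. All constants below may depend on $e$, $\gamma$ and $\rho$.

\subsection{The reduced Hamiltonian.}

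Conjugation with $\ee^{ix\cdot\Pp}$ maps the total momentum to $-i\nabla$
and $H$ to $K(-i\nabla)+U(x)$, where
\[
K(p)=\tfrac12\bigl(p-\Pp-eA(0,\rho)\bigr)^2+\Hp
\]
is the reduced Hamiltonian of the free electron. Its form domain $\Q$
carries the norm $\|\xi\|_\Q^2=\la\xi,(1+\Pp^2+\Hp)\xi\ra$, and $\Q^*$
denotes the dual space. We use two results of F.~Hiroshima \cite{Hi}, valid
for every $e$ and for the form factors of this paper: $K(p)$ is
self-adjoint on $D(\Pp^2)\cap D(\Hp)$, and $K(0)$ has at most one ground
state up to a scalar. We set
\[
E(p)=\inf\sigma(K(p)),\qquad \Sigma=E(0).
\]

\begin{proposition}\label{p0}
We have $E(p)\geq\Sigma$. The operator $K(0)$ has a normalized ground state
$\Phi$. There is $m_*\in(0,\infty)$ such that
$E(p)=\Sigma+\frac{p^2}{2m_*}+o(p^2)$ as $p\to0$.
\end{proposition}

The first two assertions are known (\cite{Hi}, \cite{HaSi}). The whole
proposition is proved in section \ref{s4}, together with the quantitative
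bounds that we need.

\section{Main results.}\label{s3}

Let $h_*=-\frac{1}{2m_*}\Delta+U$ be the hydrogen Hamiltonian with the
effective mass. Its usual normalized eigenfunctions are denoted by $f_a$,
with $a=(n_a,\ell_a,m_a)$, and its eigenvalues by
\[
\epsilon_a=-\frac{m_*\gamma^2}{2n_a^2}.
\]
Einstein's coefficients and the total decay rates are
\begin{equation}\label{einstein}
\mathsf A(a,b)=\tfrac43\,e^2(\epsilon_a-\epsilon_b)_+^3\,
|\la f_b,xf_a\ra|^2,\qquad \Gamma_a=\sum_b\mathsf A(a,b).
\end{equation}
We put the dressed electron into the orbital $f_a$ by setting
\[
\Psi_a=\ee^{-ix\cdot\Pp}(f_a\otimes\Phi).
\]

\begin{theorem}[Levels and lifetimes]\label{t1}
Let $0<\beta<1$ and $T>0$. There exist $C$ and $n_0$ such that, for every
$a=(n,\ell,m)$ with $n\geq n_0$ and $\ell\geq\beta n$, there is a real
number $\mathcal E_a$ with
\[
\Bigl|\mathcal E_a-\Sigma+\frac{m_*\gamma^2}{2n^2}\Bigr|\leq Cn^{-10/3}
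\]
and
\[
\sup_{0\leq t\leq Tn^6}
\bigl|\la\Psi_a,\ee^{-itH}\Psi_a\ra-\ee^{-it\mathcal E_a-t\Gamma_a/2}\bigr|
\leq Cn^{-1/5}.
\]
Moreover $C^{-1}n^{-5}\leq\Gamma_a\leq Cn^{-5}$.
\end{theorem}

The second theorem describes where the atom goes. Let $\Pi_{n'\ell'}$ be
the projection in $L^2(\R^3)$ onto the span of the $f_{(n',\ell',m')}$,
$|m'|\leq\ell'$. The population of this level at time $t$ is
\[
w_t(n',\ell')=\bigl\|\Pi_{n'\ell'}\,\ee^{ix\cdot\Pp}\,\ee^{-itH}\Psi_a\bigr\|^2 .
\]
Let $w^0_t(n',\ell')$ be the probability of the same level for the Markov
chain that starts at $a$ and has the generator
\[
(\LL F)(b)=\sum_c\mathsf A(b,c)\bigl(F(c)-F(b)\bigr).
\]

\begin{theorem}[Cascade]\label{t2}\
\begin{itemize}
\item[(i)] Under the hypotheses of theorem \ref{t1},
\[
\sup_{0\leq t\leq Tn^5}\ \sum_{n',\ell'}|w_t(n',\ell')-w_t^0(n',\ell')|
\leq Cn^{-1/5}.
\]
\item[(ii)] Let $n\to\infty$ and $\ell/n\to L_0\in(0,1]$. Put
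$\mathsf b=\frac23e^2m_*\gamma^4$. Let $(N(s),L(s))$, $0\leq s<s_*$, be the
maximal solution in $\{N>0,\ L>0\}$ of
\begin{equation}\label{ode}
\frac{dN}{ds}=-\mathsf b\,\frac{3N^2-L^2}{2N^2L^5},\qquad
\frac{dL}{ds}=-\frac{\mathsf b}{N^3L^2},
\end{equation}
with $N(0)=1$ and $L(0)=L_0$. Then, for every $s<s_*$, the distribution of
$(n'/n,\ell'/n)$ under $w_{sn^6}$ converges to the unit mass at
$(N(s),L(s))$.
\end{itemize}
\end{theorem}

The equations \eqref{ode} express the losses of energy and angular momentum
given by Larmor's formula, averaged over a Kepler ellipse. For circular
orbits we deduce the following corollary.

\begin{corollary}\label{c1}
Let $\ell=n-1$ and $t=sn^6$ with $0\leq s<1/(6\mathsf b)$. Define $r(t)$ by
\[
r(t)^3=\Bigl(\frac{n^2}{m_*\gamma}\Bigr)^3-\frac{4e^2\gamma}{m_*^2}\,t .
\]
In the state $\ee^{-itH}\Psi_a$ the ratio $|x|/r(t)$ tends to $1$ in
probability as $n\to\infty$.
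\end{corollary}

\begin{remark}
The level spacing and the orbital frequency are of order $n^{-3}$. Thus
theorem \ref{t1} resolves consecutive values of $n$, and theorem
\ref{t2}~(ii) covers a number of revolutions of order $n^3$. The bare mass
and the ultraviolet cutoff enter the leading terms only through $\Sigma$
and $m_*$. The charge is not renormalized.
\end{remark}

\section{Proof of proposition \ref{p0}.}\label{s4}

Let $\chi_h,\chi_s\geq0$ be smooth and radial, with $\chi_h^2+\chi_s^2=1$,
$\chi_s=1$ for $|k|\leq1$ and $\chi_s=0$ for $|k|\geq2$. For small
$\sigma>0$ let $\F_h$ and $\F_s$ be the Fock spaces over the modes
$|k|\geq\sigma$ (hard photons) and $|k|\leq2\sigma$ (soft photons). Their
energies and momenta are $H_h,P_h$ and $H_s,P_s$.

The isometry $g\mapsto(\chi_h(k/\sigma)g,\chi_s(k/\sigma)g)$ commutes with
$k$. Its second quantization embeds $\F$ in $\F_h\otimes\F_s$ and carries
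$A(x,\rho)$ to $A_h(x)+A_s(x)$, with the form factors
$\rho_h=\rho\,\chi_h(\cdot/\sigma)$ and $\rho_s=\rho\,\chi_s(\cdot/\sigma)$.
The enlarged system is the original one together with a decoupled free
field. By lemma \ref{l1} below, this enlargement affects neither the bound
$K(p)\geq\Sigma$ nor the value of $E(p)$ for $|p|\leq1/20$. We work in the
enlarged space whenever it is convenient.

Let $K_\sigma(p)$ be the reduced Hamiltonian on $\F_h$ with form factor
$\rho_h$. For complex $p$ it is defined as a sectorial form.

\begin{theorem}\label{t3}
Let $\eta>0$ be small. The following holds for all sufficiently small
$\sigma$, with constants independent of $\sigma$.
\begin{itemize}
\item[(i)] On the ball $\{p\in\C^3:|p|<\sigma^\eta\}$ there are analytic,
rotation covariant functions $E_\sigma(p)\in\C$, $\Phi_\sigma(p)\in\Q$,
$\Phi^\sharp_\sigma(p):\Q^*\to\C$ and $G(p):\Q^*\to\Q$ such that
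\[
\bigl(K_\sigma(p)-E_\sigma(p)\bigr)\Phi_\sigma(p)=0,\quad
\bigl(K_\sigma(p)-E_\sigma(p)\bigr)G(p)=1-\Phi_\sigma(p)\Phi^\sharp_\sigma(p).
\]
The first three are bounded by $C$, and $\|G(p)\|\leq C\sigma^{-1-\eta}$.
For real $p$, $E_\sigma(p)=\inf\sigma(K_\sigma(p))$. The vector
$\Phi_\sigma:=\Phi_\sigma(0)$ is normalized.
\item[(ii)] Let $p^2/2m_\sigma$ be the quadratic term of $E_\sigma(p)$.
With a suitable phase of $\Phi_\sigma$,
\begin{gather*}
|E_\sigma(0)-\Sigma|\leq C\sigma^{3/2},\qquad
\|\Phi-\Phi_\sigma\otimes\Omega\|\leq C\sigma^{1/4},\\
|m_\sigma^{-1}-m_*^{-1}|\leq C\sigma^{1/2-4\eta}.
\end{gather*}
\end{itemize}
\end{theorem}

The existence of $\Phi$ and of $m_*$ is obtained in the course of the proof.

\subsection{Main estimates.}

Let $\kappa$ be real and radial, with $|\kappa|\leq|\rho|$ and $\kappa=0$ for
$|k|<\sigma$, where $\sigma\geq0$. On the Fock space over $|k|\geq\sigma$ put
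\[
V=-\Pp-eA(0,\kappa),\quad K_\kappa(p)=\tfrac12(p+V)^2+\Hp,\quad
E_\kappa(p)=\inf\sigma(K_\kappa(p)).
\]

\begin{lemma}\label{l1}
There is $c>0$, independent of $\kappa$, such that
\begin{align}
&E_\kappa(0)\leq E_\kappa(p)\leq E_\kappa(0)+p^2/2&&(p\in\R^3),\label{dia}\\
&E_\kappa(p)\geq E_\kappa(0)+cp^2&&(|p|\leq1),\label{mass}\\
&E_\kappa(p-q)+|q|/2\geq E_\kappa(p)&&(|p|\leq1/20,\ q\in\R^3).\label{lip}
\end{align}
\end{lemma}

\begin{proof}
We keep the remainder in the usual proof of the diamagnetic inequality.
(For the Nelson model, the finiteness of the effective mass is obtained
from path measures in \cite{BS}.) Let
$\hh_\R=\{g:g(-k)=\overline{g(k)}\}$. Identify the Fock space with the
Gaussian $L^2$ space on which the $\phi(g)$, $g\in\hh_\R$, act by
multiplication. Then $a(g)\xi=\la g,\nabla\xi\ra$, where $\nabla$ is the
gradient in this space.

Conjugation with $\Gamma(i)$ replaces $A_\mu(0,\kappa)=\phi(g)$, where
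$g\in\hh_\R$, by $\phi(ig)$. This operator generates translations of the
Gaussian space, and $\Pp$ generates measure preserving maps. By Trotter's
formula $\ee^{isV_\mu}$ then preserves positivity, so that
$|\la\xi,\ee^{isV_\mu}\xi\ra|\leq\la|\xi|,\ee^{isV_\mu}|\xi|\ra$. Letting
$s\to0$ we get $\|V|\xi|\|\leq\|(V+q)\xi\|$ for every $q\in\R^3$.

Let $\xi$ be a normalized polynomial in the $\phi(g)$, with $g$ compactly
supported. Such polynomials form a form core. Write
$\nabla\xi=(\xi/|\xi|)(X+iY)$ with $X,Y$ valued in $\hh_\R$. Then
$X=\nabla|\xi|$. We choose $q=-\la\xi,V\xi\ra$ and obtain
\begin{equation}\label{rem}
\la\xi,K_\kappa(p)\xi\ra\geq\la|\xi|,K_\kappa(0)|\xi|\ra
+\||k|^{1/2}Y\|^2+\tfrac12|p+\la\xi,V\xi\ra|^2 .
\end{equation}
This gives the first inequality in \eqref{dia}. Since $|X(k)|$ and $|Y(k)|$
are even in $k$,
\[
|\la\xi,\Pp\xi\ra|\leq2\||k|^{1/2}X\|\,\||k|^{1/2}Y\|,\quad
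|\la\xi,\phi(ig)\xi\ra|\leq2\||k|^{-1/2}g\|\,\||k|^{1/2}Y\|.
\]
Hence $|\la\xi,V\xi\ra|\leq C\||k|^{1/2}Y\|$ when the energy of $\xi$ is
bounded, and \eqref{rem} gives \eqref{mass}.

The function $E_\kappa(0)+p^2/2-E_\kappa(p)$ is convex and even, and it
vanishes at $0$. It therefore lies between $0$ and $p^2/2$. This completes
\eqref{dia}. It also shows that $E_\kappa$ has Lipschitz constant at most
$3/10$ on $|p|\leq1/10$, which gives \eqref{lip} for $|q|\leq p^2$. For
$|q|\geq p^2$, \eqref{lip} follows from \eqref{dia}.
\end{proof}

Put $\hat K=K_\kappa(0)-E_\kappa(0)$. The inequality
$\hat K+p\cdot V+p^2/2\geq0$ reads
\begin{equation}\label{Vb}
\pm V_\mu\leq \hat K/s+s/2\qquad(s>0).
\end{equation}

\begin{lemma}\label{l2}
Suppose also that $\kappa=\rho$ for $|k|\geq2\sigma$. If $\sigma>0$ is small
enough, the projection $\chi=1(\hat K\leq\sigma/2)$ has rank one. Moreover
$K(0)$ has a ground state $\Phi$, and $\|a(k)\Phi\|\leq C/|k|$.
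\end{lemma}

\begin{proof}
Let $B(k)=K_\kappa(-k)-E_\kappa(0)+|k|$. By \eqref{dia}, $B(k)\geq|k|$. By
\eqref{Vb}, $B(k)\geq\hat K/2+|k|-k^2/2$. Hence
$\hat K+|k|\leq C\la k\ra B(k)$. Now \eqref{Vb} with $s=|k|^{1/2}$ gives
$\|B(k)^{-1/2}V\chi\|\leq C\la k\ra^{1/2}$ for $|k|\geq\sigma$.

The pull through formula is
\[
B(k)\,a(k)\chi-a(k)\chi\,\hat K=e\,c_\kappa(k)\pi_kV\chi .
\]
The spectra of $B(k)$ and $\hat K\chi$ are separated, so its only solution is
\[
a(k)\chi=e\,c_\kappa(k)\int_0^\infty
\ee^{-tB(k)}\pi_kV\chi\,\ee^{t\hat K}\,dt .
\]
Since $\|B(k)^{1/2}\ee^{-tB(k)}\|\leq Ct^{-1/2}\ee^{-3t|k|/4}$, we find
\begin{equation}\label{pt}
\|a(k)\chi\|\leq C\la k\ra^{1/2}|\rho(k)|/|k| .
\end{equation}
The difference $(a(k)-a(k'))\chi$ solves an equation of the same form. On a
fixed compact subset of $\R^3\setminus\{0\}$, and for small $\sigma$, its
right hand side is $O(|k-k'|)$ after multiplication by $B(k)^{-1/2}$. Thus
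$a(k)\chi$ is Lipschitz there, uniformly in $\sigma$.

Take unit vectors in the range of $\chi$ along a sequence $\sigma\to0$. The
right hand side of \eqref{pt} is square integrable, so their photon numbers
are bounded. The Kolmogorov-Riesz criterion applies in each sector with a
fixed number of photons. Hence a subsequence converges in norm.

By \eqref{std} the forms of $K_\kappa(0)$ and $K(0)$ differ by
$O(\sigma^{1/2})\|\xi\|_\Q^2$. By \eqref{dia} the uncoupled modes
$|k|<\sigma$ do not lower $E_\kappa(0)$. Thus $E_\kappa(0)\to\Sigma$. By
lower semicontinuity the limit is a ground state of $K(0)$, and it inherits
\eqref{pt}. If $\chi$ had rank at least two along a sequence, we would get
two orthogonal ground states of $K(0)$, which is impossible.
\end{proof}

\subsection{Proof of (i) of theorem \ref{t3}.}

Let $\theta=\eta/63$, which we assume to be less than $10^{-3}$. Put
$\sigma_j=\sigma_0^{(1+\theta)^j}$. We choose $\sigma_0$ in a fixed interval
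$[s_0^{1+\theta},s_0]$, with $s_0$ small, so that $\sigma$ is one of the
$\sigma_j$. Let $K_j(p)$ and $V_j$ be the operators on the Fock space over
$|k|\geq\sigma_j$ with form factor $\rho_h1_{|k|\geq\sigma_j}$. Set
\[
r_j=8^{-j}\min(\sigma_0^{3/4},\sigma_j^{60\theta}).
\]
In this subsection resolvents are measured from $\Q^*$ to $\Q$, and forms
from $\Q$ to $\Q^*$. We prove the following statement by induction, with
$M_j=C_0^{j+1}$ and $C_0$ independent of $s_0$.

\medskip\noindent
$(I_j)$ \emph{For $|p|<r_j$ the operator $K_j(p)$ has an algebraically
simple eigenvalue $E_j(p)$. It is analytic in $p$ and is the bottom of the
spectrum for real $p$. The resolvent
$R_j(p,\zeta)=(K_j(p)-E_j(p)-\zeta)^{-1}$ satisfies}
\[
\|R_j(p,\zeta)\|\leq M_j/|\zeta|\qquad
\text{for }0<|\zeta|\leq r_j,\quad\Re\zeta\leq\sigma_j/4 .
\]

For $s_0$ small we have $\max(M_j,8^j)\leq\sigma_j^{-\theta}$ and
$r_j+\sigma_j/r_j\leq2\sigma_j^{60\theta}$.

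It is enough to find a reference value $E$ with two properties. The
resolvent of $K_j(p)$ at $E+z$ should be bounded by a constant times
$1/|z|$ on
\[
Z_j=\{\sigma_j/100\leq|z|\leq2r_j,\ \Re z\leq\sigma_j/3\},
\]
and the Riesz projection of the circle $|z|=\sigma_j/100$ should have rank
one. The bound in $(I_j)$ then follows, with twice this constant, from the
maximum principle for $\zeta R_j(p,\zeta)$. The perturbations below can be
switched on continuously without any spectrum entering $E+Z_j$. This gives
the rank, and also the assertion for real $p$.

For $j=0$ we take $E=\inf\sigma(K_0(0))$. By \eqref{Vb}, the form
$p\cdot V_0+p^2/2$ is bounded by $C\sigma_0^{1/4}(\hat K+\sigma_0)$. So
$(I_0)$ follows from lemma \ref{l2} and a Neumann series.

Assume $(I_j)$. We have $\Re K_j(p)\geq E_j(0)-|p|^2/2$ by \eqref{dia}. The
Borel-Carath\'eodory and Cauchy inequalities therefore give
\begin{equation}\label{grad}
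|E_j(p)-E_j(0)|\leq Cr_j^2,\qquad|\nabla E_j(p)|\leq Cr_j
\qquad(|p|\leq r_j/2).
\end{equation}
Let $H'$, $P'$ and $A'$ be the energy, the momentum and the vector potential
at $0$ of the shell $\sigma_{j+1}\leq|k|<\sigma_j$. Then
$K_{j+1}(p)=K^0+W$, where
\[
K^0=K_j(p-P')+H',\qquad W=-e(p-P'+V_j)\cdot A'+\tfrac12e^2A'^2 .
\]
Fix $|p|<r_{j+1}$ and $z\in Z_{j+1}$, and let $R=(K^0-E_j(p)-z)^{-1}$.

Consider a point $(q,y)$ of the joint spectrum of $(P',H')$. Then
$|q|\leq y$, and $y=0$ or $y\geq\sigma_{j+1}$. If $y\leq r_j/4$, the operator
$R$ equals $R_j(p-q,\zeta)$ with $\zeta=z-y+O(r_jy)$, by \eqref{grad}, and
$(I_j)$ applies. If $y>r_j/4$, the real part of $K^0-E_j(p)-z$ is at least
$y/2$ by \eqref{dia} and \eqref{grad}. As a form it is then at least
$c\min(y,1)\|\cdot\|_\Q^2$. Altogether
\[
R=w^{1/2}\tilde R\,w^{1/2},\qquad w=1+(|z|+H')^{-1},\qquad
\|\tilde R\|\leq CM_j .
\]
The same argument shows that $E_j(p)$ is the only point of the spectrum of
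$K^0$ inside the small circle.

Let $\tilde W=w^{1/2}Ww^{1/2}$ and $\lambda=\sigma_j^{-\theta}$. Thus
$\sigma_j/\sigma_{j+1}=\lambda$ and $M_j\leq\lambda$. By \eqref{std},
$\|A'\xi\|\leq C\sigma_j^{1/2}\|(H'+\sigma_j)^{1/2}\xi\|$. This only gives
$\|\tilde W\|\leq C\lambda$. We claim however that
\begin{equation}\label{RWR}
\|\tilde R\tilde W\tilde R\|\leq C\lambda^{-3}.
\end{equation}

Let $\chi=1(H'\leq\lambda^{10}\sigma_j)$ and $W_1=\chi W\chi$. Since $A'$
changes $H'$ by at most $\sigma_j$, the form $W-W_1$ involves on both sides
only states with $H'\geq(\lambda^{10}-2)\sigma_j$. Its contribution to
$\tilde W$ is therefore $O(\lambda^{-5})$, and its contribution to
\eqref{RWR} is $O(\lambda^{-3})$. The terms $P'\cdot A'$ and $A'^2$ of $W_1$
are $O(\lambda^{15}\sigma_j^2)$. They contribute $O(\lambda^{18}\sigma_j)$.

For the remaining term put $R_*=R_j(p,z)$ and $\Delta=K^0-K_j(p)$. On the
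range of $\chi$ we have $\|\Delta\|\leq C\lambda^{10}\sigma_j$ and
\[
R=(1-R\Delta)R_*=R_*(1-\Delta R),
\]
where both brackets are $O(\lambda^{12})$. The operator $R_*$ commutes with
$\chi A'\chi$, whose norm is $O(\lambda^5\sigma_j)$. By Cauchy's estimate in
$p$ and \eqref{grad},
\[
R_*(p+V_j)R_*=-\nabla_pR_j(p,z)+\nabla E_j(p)R_*^2
=O\Bigl(\frac{\lambda}{r_j|z|}+\frac{r_j\lambda^2}{|z|^2}\Bigr).
\]
Finally $w^{-1}\leq C\lambda^{11}|z|$ on the range of $\chi$. This term thus
contributes at most $C\lambda^{43}(\sigma_j/r_j+r_j)\leq C\lambda^{-17}$,
and \eqref{RWR} is proved.

It follows that $\|(\tilde W\tilde R)^2\|\leq C\lambda^{-2}$. The Neumann
series
\[
\tilde R-\tilde R\tilde W\tilde R\sum_{i\geq0}(-\tilde W\tilde R)^i
\]
converges, and its sum is $\tilde R+O(\lambda^{-1})$. So the resolvent of
$K_{j+1}(p)$ at $E_j(p)+z$ is bounded by $CM_j/|z|$. This proves $(I_{j+1})$.

When $\sigma_j=\sigma$, let $\Pi(p)$ be the Riesz projection and $G(p)$ the
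regular part of $R_j(p,\zeta)$ at $\zeta=0$. On $|p|<\sigma^{61\theta}$ they
are bounded by $\sigma^{-\theta}$ and $C\sigma^{-1-\theta}$. Hence
$\Pi(p)-\Pi(0)=O(\sigma^\theta)$ for $|p|<\sigma^\eta$. It remains to set
$\Phi_\sigma(p)=\Pi(p)\Phi_\sigma$ and
$\Phi^\sharp_\sigma(p)=\la\Phi_\sigma,\Pi(p)\,\cdot\,\ra/
\la\Phi_\sigma,\Pi(p)\Phi_\sigma\ra$.\qed

\subsection{Proof of (ii) of theorem \ref{t3}.}

Let $A_s^-$ be the annihilation part of $A_s(0)$, and put
$V^0=p-P_s-P_h-eA_h(0)$. By transversality,
\begin{equation}\label{split}
\begin{split}
\la\xi,K(p)\xi\ra={}&\la\xi,(K_\sigma(p-P_s)+H_s)\xi\ra\\
&-2e\Re\la V^0\xi,A_s^-\xi\ra+\tfrac12e^2\|A_s(0)\xi\|^2 .
\end{split}
\end{equation}
Let $|p|\leq2\sigma^{1/4}$. Trial states without soft photons give
$E(p)\leq E_\sigma(p)+C\sigma^2$. The middle term of \eqref{split} is bounded
by $\frac12H_s+C\sigma K_\sigma(p-P_s)$. With \eqref{lip} we get
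\begin{equation}\label{Ediff}
|E(p)-E_\sigma(p)|\leq C\sigma .
\end{equation}

By lemma \ref{l2}, $\|A_s^-\Phi\|\leq C\sigma^{3/2}$, and the number of soft
photons in $\Phi$ is $O(\sigma)$. So \eqref{split} gives
\[
E_\sigma(0)\leq\la\Phi,(K_\sigma(-P_s)+H_s)\Phi\ra\leq\Sigma+C\sigma^{3/2}
\leq E_\sigma(0)+C\sigma^{3/2}.
\]
Together with the gap $\sigma/2$ of $K_\sigma(0)$, this proves the first two
estimates in (ii).

By (i) and rotation invariance,
$E_\sigma(p)=E_\sigma(0)+p^2/2m_\sigma+O(|p|^4\sigma^{-4\eta})$. Thus
\eqref{Ediff} gives
\[
\Bigl|\frac{2(E(p)-\Sigma)}{p^2}-\frac1{m_\sigma}\Bigr|\leq C\sigma^{1/2-4\eta}
\qquad\text{for }\sigma^{1/4}\leq|p|\leq2\sigma^{1/4}.
\]
Summing over dyadic scales, we see that the quotient has a limit $1/m_*$ as
$p\to0$, and we get the third estimate. The limit is positive by
\eqref{mass}. This proves theorem \ref{t3} and proposition \ref{p0}.\qed

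\section{Proof of theorem \ref{t1}.}\label{s5}

From now on
\[
\sigma=n^{-3+\delta},\qquad\eta=\delta/10,
\]
with $\delta>0$ small. A bound $n^{q+}$ means $Cn^{q+c\delta}$ with $c$
independent of $\delta$. Only finitely many such exponents occur, and
$\delta$ is fixed at the end. A quantity is \emph{negligible} if it is
$O(n^{-N_0})$, where $N_0$ can be made as large as we wish by carrying the
constructions below to a sufficiently high finite order.

We conjugate with $\ee^{ix\cdot P_h}$ and write $P=-i\nabla$ and
$V=P-P_h-eA_h(0)$. Then
\begin{equation}\label{Hh}
H=\tfrac12(V-eA_s(x))^2+H_h+H_s+U .
\end{equation}
The atom without soft photons is described by
\[
h=K_\sigma(P)+U\quad\text{on }L^2(\R^3)\otimes\F_h,\qquad i[h,x]=V .
\]
On these larger spaces $\|\cdot\|_\Q$ denotes the form norm of $h$ or of
$h+H_s$.

\subsection{Hydrogenic wave packets.}

Let $I(\beta)=\{b:\beta n\leq\ell_b<n_b\leq n/\beta\}$ and
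$|a-b|=|n_a-n_b|+|\ell_a-\ell_b|+|m_a-m_b|$. All families below are indexed
by a set $I=I(\beta')$, and all bounds are uniform in the index. The
constructions work for every $\beta'>0$. In each of the finitely many
expansions that we make, the summation index runs over a set $I(\beta'')$
with $\beta''<\beta'$. We do not mention this again.

Let $\D$ be the class of non-commutative polynomials in $x_\mu/n^2$,
$n^2/|x|$ and $nP_\mu$ whose degrees and coefficients are bounded as
$n\to\infty$. Then
\begin{equation}\label{DD}
n^2h_*\in\D,\qquad[\D,\D]\subset n^{-1}\D .
\end{equation}

A matrix $(M_{ba})$ is \emph{banded of size $M$} if, up to negligible terms,
it vanishes for $|\ell_a-\ell_b|+|m_a-m_b|>C$ and satisfies
$|M_{ba}|\leq C_jM\la a-b\ra^{-j}$ for all $j$. Its norm is then $O(M)$.

A family $(g_a)$ in $L^2(\R^3)$ is a \emph{packet} if the $g_a$ are supported
in a shell $cn^2\leq|x|\leq Cn^2$, contain only spherical harmonics with
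$|\ell-\ell_a|+|m-m_a|\leq C$, and satisfy
\[
\|(n^3(h_*-\epsilon_a))^jg_a\|\leq C_j\qquad\text{for all }j .
\]
We use three properties of packets.

\begin{itemize}
\item[(P1)] $\D$ maps packets to packets. Indeed, ellipticity of $n^2h_*$ on
the shell bounds all $(nP)^\alpha g_a$, and $n^3[h_*,\D]\subset\D$ by
\eqref{DD}.
\item[(P2)] The classically allowed region of $f_a$ lies in
$\ell_a^2/(2m_*\gamma)\leq|x|\leq2n_a^2/(m_*\gamma)$. By Agmon's estimate for
the radial equation, cutting $f_a$ off smoothly outside a larger shell
causes errors $O(n^{-\infty})$ and produces a packet. We do not distinguish
it from $(f_a)$.
\item[(P3)] For two packets, $\la g'_b,g_a\ra$ is banded of size $1$, because
$|\epsilon_a-\epsilon_b|\geq cn^{-3}|n_a-n_b|$. By the spectral theorem
$g_a=\sum_b\la f_b,g_a\ra f_b$ up to a negligible multiple of a packet. A
banded matrix of size $1$ maps packets to packets.
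\end{itemize}

A family $(y_a)$ in $L^2(\R^3)\otimes\F_h$ is \emph{local of size $M$} if, up
to negligible terms in the form norm, $y_a=\sum_ig_{a,i}\otimes\xi_i$. Here
the number of terms is bounded, the $(g_{a,i})$ are packets and
$\|\xi_i\|_\Q\leq CM$. By (P1) and (P3),
\begin{equation}\label{schur}
\Bigl\|\sum_ac_ay_a\Bigr\|_\Q\leq CM\|c\|_{\ell^2}.
\end{equation}

We fix smooth radial cutoff functions $\vartheta_1$ and $\vartheta$ of
$x/n^2$, with values in $[0,1]$ and compact supports. We require that
$\vartheta_1=1$ on a sufficiently large ball, which contains the supports of
all our packets, and that $\vartheta=1$ near the support of $\vartheta_1$.

\subsection{The levels of the atom without soft photons.}

\begin{lemma}\label{l3}
There are unit vectors $u_a\in D(h)$, which transform under rotations like
the $f_a$, and real numbers $E_a$, independent of $m_a$, with the following
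properties.
\begin{itemize}
\item[(a)] $(h-E_a)u_a$ and $\la u_b,u_a\ra-\delta_{ab}$ are negligible. We
have $|E_a-\Sigma-\epsilon_a|\leq n^{-7/2+}$, and $u_a-f_a\otimes\Phi_\sigma$
is local of size $n^{-1/2+}$.
\item[(b)] Let $1\leq|\alpha|=j\leq4$. The matrix
$x^\alpha_{ba}=\la u_b,\vartheta x^\alpha u_a\ra$ is banded of size $n^{2j}$,
and $\vartheta x^\alpha u_a-\sum_bx^\alpha_{ba}u_b$ is local of size
$n^{2j-2+}$.
\item[(c)] Let $D=\vartheta x^\alpha V_\mu+V_\mu\vartheta x^\alpha$. Then
\[
Du_a=\sum_bD_{ba}u_b+i(h-E_a)z_a+r_a .
\]
Here $(D_{ba})$ is banded of size $n^{2j-1}$, the family $z_a\in D(h)$ is
local of size $n^{2j+}$, and $\|\sum c_ar_a\|\leq n^{2j-2+}\|c\|_{\ell^2}$.
The matrix $(D_{ba})$ is hermitian up to an error of norm $n^{2j-2+}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: an intertwining operator.} We consider maps
$f\mapsto\sum_iD_if\otimes\xi_i$ with a bounded number of terms and
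$D_i\in\D$. The size of such a map is $\max\|\xi_i\|$, taken in $\Q$ for $J$
below and in $\Q^*$ for $S$.

If $b(p)$ is one of the analytic functions of theorem \ref{t3}, then $b(P)$
denotes its Taylor polynomial of high degree, evaluated at $P$. By Cauchy's
estimate the term of degree $j$ has size
$O((\sigma^{-\eta}/n)^j\sup\|b\|)$. So the identities of theorem
\ref{t3}~(i) hold for $b(P)$ up to negligible terms.

We look for a map $J$ and a scalar operator $h_{\rm eff}$ such that
$S=hJ-Jh_{\rm eff}$ is negligible. We start from $J=\Phi_\sigma(P)$ and
$h_{\rm eff}=E_\sigma(P)+U$. By theorem \ref{t3},
\begin{equation}\label{Jsize}
J-1\otimes\Phi_\sigma\ \text{ has size }n^{-1+},\qquad
h_{\rm eff}-\Sigma-h_*\in n^{-7/2+}\D .
\end{equation}
Up to negligible terms $S=[U,\Phi_\sigma(P)]$, which has size $n^{-4+3\eta}$
by \eqref{DD}. Given $J$, $h_{\rm eff}$ and $S$, we set
\[
J'=J-G(P)S,\qquad h'_{\rm eff}=h_{\rm eff}+\Phi^\sharp_\sigma(P)S .
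\]
The new error is, up to negligible terms,
\[
S'=G(P)S\,h_{\rm eff}-(E_\sigma(P)+U)\,G(P)S
-(J'-\Phi_\sigma(P))\,\Phi^\sharp_\sigma(P)S .
\]
The first two terms are $[G(P)S,h_*]$ plus terms in which $G(P)S$ is
multiplied by an element of $n^{-7/2+}\D$. By \eqref{DD} their size is at
most $Cn^{-3}\sigma^{-1-\eta}\leq Cn^{-\delta/2}$ times that of $S$. The last
term gains a factor $n^{-1+}$. The relations \eqref{Jsize} and the rotation
covariance are preserved. After finitely many steps $S$ is negligible.

\emph{Step 2: proof of (a).} In the sector $(\ell_a,m_a)$ the eigenvalue
$\epsilon_a$ of $h_*$ is simple, and it lies at a distance at least $cn^{-3}$
from the rest of the spectrum. By (P3) the reduced resolvent maps packets in
this sector to $n^3$ times packets. In view of \eqref{Jsize} and (P1), each
order of the Rayleigh-Schr\"odinger series for $h_{\rm eff}$ gains a factor
$n^{-1/2+}$. Truncating it, we obtain
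$E_a=\Sigma+\epsilon_a+O(n^{-7/2+})$ and $\tilde f_a$. Here $\tilde f_a-f_a$
is $n^{-1/2+}$ times a packet, and $(h_{\rm eff}-E_a)\tilde f_a$ is a
negligible multiple of a packet.

Thus $(h-E_a)J\tilde f_a$ is negligible in the dual form norm. Since $h$ is
self-adjoint, $\Im E_a$ is negligible and we drop it. We define $u_a$ by
normalizing $i(h-E_a+i)^{-1}J\tilde f_a$. This vector differs negligibly from
$J\tilde f_a$ in the form norm, and $(h-E_a)u_a$ is negligible in norm.
Vectors with different $(\ell,m)$ are orthogonal. For equal $(\ell,m)$ and
$a\neq b$ we use $|E_a-E_b|\geq cn^{-3}$.

\emph{Step 3: proof of (b) and (c).} Let $(g_a)$ be a packet. By (P3),
$g_a=\sum_b\la f_b,g_a\ra\tilde f_b$ up to $n^{-1/2+}$ times a packet. By
iteration, $Jg_a$ is a banded combination of the $u_b$, of size $1$. Now
\[
x^\alpha J\tilde f_a=Jx^\alpha\tilde f_a+[x^\alpha,J]\tilde f_a ,
\]
and $[x^\alpha,J]$ has size $n^{2j-2+}$ by \eqref{DD} and \eqref{Jsize}.
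Taking scalar products with $u_b$ identifies the coefficients up to a banded
matrix of size $n^{2j-2+}$. This proves (b).

Let $y_a$ be the remainder in (b) for the monomial $x_\mu$. It belongs to
$D(h)$ and is local of size $n^{0+}$. We apply $i(h-E_a)$ and get, up to
negligible terms,
\[
V_\mu u_a=i\sum_b(E_b-E_a)(x_\mu)_{ba}u_b+i(h-E_a)y_a .
\]
The matrix on the right is banded of size $n^{-1}$. We multiply by
$2\vartheta x^\alpha$, use (b) again, and put $z_a=2\vartheta x^\alpha y_a$.
The commutators of $\vartheta x^\alpha$ with $h$ and with $V_\mu$ are
$O(n^{2j-2})$ from the form domain to the Hilbert space. They go into $r_a$
by \eqref{schur}. Finally $D_{ba}$ differs from $\la u_b,Du_a\ra$ by
$i(E_b-E_a)\la u_b,z_a\ra+\la u_b,r_a\ra$, which has norm at most
$n^{2j-2+}$.
\end{proof}

\subsection{The soft photons.}

We apply the Power-Zienau-Woolley transformation
$\U=\ee^{-iex\cdot A_s(0)}$ to \eqref{Hh}. With
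$\tilde A(x)=A_s(x)-A_s(0)$ we have, on vectors with bounded support in $x$,
\begin{equation}\label{PZW}
\U H\U^\star=h+H_s+e\sum_\mu x_\mu\phi(g_\mu)+s_\sigma x^2
-eV\cdot\tilde A(x)+\tfrac12e^2\tilde A(x)^2 .
\end{equation}
Here $g_\mu=i|k|c_{\rho_s}\pi_k\mathbf e_\mu$, and $s_\sigma=O(\sigma^3)$ is a
constant. We drop the last term, expand $\tilde A$ to fourth order in $x$,
and cut off large $x$. This gives
\[
H^\flat=h+H_s+W,\qquad W=s_\sigma\vartheta x^2+\sum_\nu D_\nu\,\phi(g_\nu).
\]
The finite sum has two kinds of terms.
\begin{itemize}
\item The dipole terms $\nu=\mu$, with $D_\mu=e\vartheta x_\mu$. We set
$j_\nu=1$.
\item The terms $\nu=(\alpha,\mu)$, where $1\leq j_\nu:=|\alpha|\leq4$, with
\[
D_\nu=-\tfrac e2(\vartheta x^\alpha V_\mu+V_\mu\vartheta x^\alpha),\qquad
g_\nu=\frac{(-ik)^\alpha}{\alpha!}\,c_{\rho_s}\pi_k\mathbf e_\mu .
\]
\end{itemize}
We have $\|D_\nu\xi\|\leq Cn^{2j_\nu}\|\xi\|_\Q$ and
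$\|g_\nu\|\leq C\sigma^{1+j_\nu}$. By \eqref{std} the form $W$ is bounded by
$n^{-5/2+}\|\xi\|_\Q^2$. So $\ee^{-itH^\flat}$ is bounded in the form norm,
uniformly in $t$ and $n$.

Let $a=(n,\ell,m)$ be the initial level. We put
\[
\psi_t=\ee^{-itH^\flat}(u_a\otimes\Omega),\qquad
\mathcal C(\tau)=\la g_1,\ee^{-i\tau|k|}g_1\ra,\qquad
\hat{\mathcal C}(\omega)=\int_0^\infty\mathcal C(\tau)\ee^{i\tau\omega}d\tau .
\]
A direct computation gives
\begin{equation}\label{ReC}
2\Re\hat{\mathcal C}(\omega)=\tfrac43\,\omega_+^3\,\rho_s(\omega)^2 .
\end{equation}

\begin{lemma}\label{l4}
For all $t\geq0$, and with $j=j_\nu$,
\begin{gather}
\|a(g_\nu)\psi_t\|+\sigma^{-1}\|a(|k|g_\nu)\psi_t\|\leq\sigma^{1+j}n^{-1+},
\qquad\|\phi(g_\nu)\psi_t\|\leq C\sigma^{1+j},\label{f1}\\
\la\psi_t,H_s\psi_t\ra\leq t\,n^{-8+}.\label{f2}
\end{gather}
Let $B_\mu=\int_0^\infty\mathcal C(\tau)\,\ee^{-i\tau h}D_\mu\ee^{i\tau h}d\tau$.
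Then
\begin{equation}\label{f3}
|\la\xi,(a(g_\mu)+iB_\mu)\psi_t\ra|\leq
\bigl(n^{-8+}+n^{-7+}\la\sigma t\ra^{-3}\bigr)\|\xi\|_\Q .
\end{equation}
\end{lemma}

\begin{proof}
Here and below, Heisenberg equations for $\phi(g)$ and $H_s$ are justified by
writing them first for $\ee^{is\phi(g)}$ and $\ee^{isH_s}$, which preserve
the form domain, and then differentiating at $s=0$. Since $\psi_0$ contains
no soft photon, they give
\begin{equation}\label{YF}
a(g)\psi_t=-i\sum_{\nu'}\int_0^t\la g,\ee^{-i\tau|k|}g_{\nu'}\ra\,
\ee^{-i\tau H^\flat}D_{\nu'}\psi_{t-\tau}\,d\tau .
\end{equation}
For $g=g_\nu$ the kernel is a multiple of
$\int_0^\infty\omega^{1+j+j'}\rho_s(\omega)^2\ee^{-i\tau\omega}d\omega$, where
$j'=j_{\nu'}$. Integrating by parts, we bound it by
$C\sigma^{2+j+j'}\la\sigma\tau\ra^{-4}$. The term $\nu'$ of \eqref{YF} is
therefore $O(\sigma^{1+j}(\sigma n^2)^{j'})$. For $g=|k|g_\nu$ we gain a
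factor $\sigma$. This proves \eqref{f1}. The time derivative of
$\la\psi_t,H_s\psi_t\ra$ is bounded by
$2\sum_\nu\|D_\nu\psi_t\|\,\|a(|k|g_\nu)\psi_t\|$, whence \eqref{f2}.

Now let $g=g_\mu$. The terms $\nu'=(\alpha,\mu')$ with $|\alpha|=1$ vanish,
because the integrand of the kernel is odd in $k$. Those with $|\alpha|\geq2$
are bounded by $n^{-8+}$. For the dipole terms the kernel is
$\delta_{\mu\mu'}\mathcal C(\tau)$.

Put $D(s)=\ee^{-ish}D_\mu\ee^{ish}$. This operator commutes with the soft
field, and it is $O(n^2)$ both on the Hilbert space and on the form domain.
Duhamel's formula gives
\[
\la\xi,\ee^{-i\tau H^\flat}D_\mu\psi_{t-\tau}-D(\tau)\psi_t\ra
=-i\int_0^\tau\la\ee^{isH^\flat}\xi,[W,D(\tau-s)]\psi_{t-s}\ra\,ds .
\]
In the integrand we let $D_\nu$ act to the left and $\phi(g_\nu)$ to the
right. By \eqref{f1} it is bounded by $n^{-2+}\|\xi\|_\Q$. It remains to note
that $\int_0^\infty\tau|\mathcal C(\tau)|\,d\tau\leq C\sigma^2$ and
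$\int_t^\infty|\mathcal C(\tau)|\,d\tau\leq C\sigma^3\la\sigma t\ra^{-3}$.
\end{proof}

In particular, \eqref{f1} gives
\begin{equation}\label{Wb}
|\la\xi,W\psi_t\ra|\leq n^{-4+}\|\xi\|_\Q .
\end{equation}
The next lemma shows that $\psi_t$ follows the true evolution. In it,
$\Psi_a$ is written in the representation \eqref{Hh}.

\begin{lemma}\label{l5}
For $0\leq t\leq Tn^6$,
\[
\|\ee^{-itH}\Psi_a-\psi_t\|+\|(1-\vartheta_1)\psi_t\|\leq n^{-1/4+}.
\]
\end{lemma}

\begin{proof}
Let $\lambda=\Sigma+\epsilon_a/2$ and $\chi=1(H\leq\lambda)$. We first
localize the range of $\chi$ by Agmon's method (compare \cite{Gr}). Let
$R=4\gamma/|\epsilon_a|$, and let $f(x)$ be real, bounded and Lipschitz, with
$f=0$ for $|x|\leq R$. Since $H\geq\Sigma+U$, the localization formula gives
\[
\Re\la f^2\xi,(H-\lambda)\xi\ra\geq
\tfrac14|\epsilon_a|\,\|f\xi\|^2-\tfrac12\||\nabla f|\xi\|^2 .
\]
We let $\xi$ run through approximate eigenvectors of $\chi f^2\chi$ at the
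top of its spectrum. The upper limit of the left hand side is then at most
$0$. Hence $|\epsilon_a|\|f\chi\|^2\leq2\||\nabla f|\chi\|^2$. We apply this
to bounded truncations of $f=\ee^{\mu(|x|-R)_+}-1$, where
$\mu^2=|\epsilon_a|/8$, and find $\|f\chi\|\leq1$. Thus the range of $\chi$
is $O(\ee^{-cn})$ in the region where $\vartheta_1\neq1$.

Let $\Delta=\U H\U^\star-H^\flat$. On the support of $\vartheta_1$ this form
consists of $\frac12e^2\tilde A^2$ and of $V$ times the Taylor remainder of
$\tilde A$. By \eqref{std} this remainder, applied to a vector $\xi$, is
bounded there by $C(\sigma n^2)^5\sigma^{1/2}\|\xi\|_\Q$. In the same region
$\|\tilde A\xi\|\leq n^{-5/2+}\|\xi\|_\Q$, while
$\|\tilde A\psi_t\|\leq n^{-4+}$ by \eqref{f1}. Therefore
\begin{equation}\label{Del}
|\la\vartheta_1\xi,\Delta\psi_t\ra|\leq n^{-13/2+}\|\vartheta_1\xi\|_\Q .
\end{equation}

Let $v=\U^\star\vartheta_1\psi_0$. By lemma \ref{l3}, \eqref{Wb} and
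\eqref{Del}, $(H-E_a)v$ is bounded by $n^{-4+}$ in the dual form norm. Since
$\lambda-E_a\geq cn^{-2}$, we get $\|(1-\chi)v\|\leq n^{-2+}$. Consider
\[
o(t)=\la\vartheta_1\U\,\ee^{-itH}\chi v,\psi_t\ra .
\]
Its derivative is the sum of a term estimated by \eqref{Del} and of a term
containing $[H,\vartheta_1]$, which is exponentially small. Thus
$\Re o(t)\geq1-n^{-1/2+}$ for $t\leq Tn^6$. All the vectors involved have
norm at most $1$. Hence
\[
\|\ee^{-itH}v-\U^\star\vartheta_1\psi_t\|+\|(1-\vartheta_1)\psi_t\|
\leq n^{-1/4+}.
\]
By \eqref{std} and \eqref{f2},
\[
\|(\U^\star-1)\vartheta_1\psi_t\|\leq
Cn^2\sigma^{1/2}\|(H_s+\sigma)^{1/2}\psi_t\|\leq n^{-1/2+}.
\]
Finally $\|\Psi_a-\psi_0\|\leq n^{-1/2+}$ by theorem \ref{t3}~(ii) and lemma
\ref{l3}~(a).
\end{proof}

\subsection{End of the proof of theorem \ref{t1}.}

Since $n^{-2}xf_b$ is a packet,
\begin{equation}\label{mom}
\sum_c\mathsf A(b,c)\,|b-c|^j\leq C_jn^{-5}\qquad(b\in I,\ j\geq0).
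\end{equation}
For the lower bound on $\Gamma_a$, let $d\mu(\omega)$ be the spectral measure
of $\epsilon_a-h_*$ in $xf_a$. Then $\int\omega^2d\mu=\gamma^2/n^2$ and
$\int\omega^4d\mu\leq Cn^{-8}$. H\"older's inequality gives
$\int|\omega|\,d\mu\geq cn$. By the sum rule $\int\omega\,d\mu=-3/(2m_*)$ we
also have $\int\omega_+d\mu\geq cn$. The positive part of the support lies
above $cn^{-3}$. Hence $\Gamma_a\geq cn^{-5}$.

Write $x_{bc}=\la u_b,\vartheta xu_c\ra\in\C^3$. By lemma \ref{l3}~(a), the
matrix $x_{bc}-\la f_b,xf_c\ra$ is banded of size $n^{3/2+}$. Also
$\rho_s(\omega)=1+O(\omega^2)$ for $\omega\leq\sigma$. So \eqref{ReC} gives
\begin{equation}\label{rates}
2e^2|x_{bc}|^2\Re\hat{\mathcal C}(E_b-E_c)-\mathsf A(b,c)
\quad\text{is banded of size }n^{-11/2+}.
\end{equation}

Let $c_b(t)=\la u_b\otimes\Omega,\psi_t\ra$. Up to a negligible term,
\begin{equation}\label{ca}
(i\partial_t-E_a)c_a=s_\sigma\la\vartheta x^2u_a\otimes\Omega,\psi_t\ra
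+\sum_\nu\la D_\nu u_a\otimes\Omega,a(g_\nu)\psi_t\ra .
\end{equation}

In the terms $\nu=(\alpha,\mu)$ we insert lemma \ref{l3}~(c). By \eqref{f1}
everything is bounded by $n^{-6+}$, except for a multiple of
$\la(h-E_a)z_a\otimes g_\nu,\psi_t\ra$. Since
$\|z_a\otimes g_\nu\|_\Q\leq n^{-4+}$, \eqref{Wb} gives
\[
\la(h-E_a)z_a\otimes g_\nu,\psi_t\ra
=(i\partial_t-E_a)\la z_a\otimes g_\nu,\psi_t\ra+O(n^{-7+}).
\]

In the other terms of \eqref{ca} we use \eqref{f3} and lemma \ref{l3}~(a),
(b). Their sum is $\sum_cN_{ac}c_c$, up to an error
$n^{-6+}+n^{-5+}\la\sigma t\ra^{-3}$, where
\[
N_{ac}=s_\sigma(x^2)_{ac}
-ie^2\sum_bx_{ab}\cdot x_{bc}\,\hat{\mathcal C}(E_c-E_b).
\]
This matrix is banded of size $n^{-5+}$. It is rotation invariant, so that
$N_{ac}=0$ unless $(\ell_c,m_c)=(\ell_a,m_a)$. For such $c\neq a$ we have
$|E_c-E_a|\geq cn^{-3}$, and by \eqref{Wb}
\[
c_c=(E_c-E_a)^{-1}\bigl((i\partial_t-E_a)c_c+O(n^{-4+})\bigr).
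\]

We move all the terms containing $i\partial_t-E_a$ to the left hand side. We
obtain a function $\tilde c=c_a+O(n^{-2+})$ such that
\[
|(i\partial_t-E_a-N_{aa})\tilde c|\leq n^{-6+}+n^{-5+}\la\sigma t\ra^{-3}.
\]
By \eqref{rates}, $\Im N_{aa}=-\Gamma_a/2+O(n^{-11/2+})$. Set
$\mathcal E_a=E_a+\Re N_{aa}$. Since $\Gamma_a\geq cn^{-5}$, integration gives
\[
\sup_{t\geq0}|c_a(t)-\ee^{-it\mathcal E_a-t\Gamma_a/2}|\leq n^{-1/2+}.
\]
The theorem follows from lemma \ref{l5} when $\delta$ is small enough.\qed

\section{Proof of theorem \ref{t2}.}\label{s6}

\subsection{The master equation.}

Let $\xi_b(t)=\la u_b,\psi_t\ra\in\F_s$ be the partial scalar product. For a
function $F$ on the levels put
\[
\la F\ra_t=\sum_{b\in I}F(b)\,\|\xi_b(t)\|^2 .
\]

\begin{lemma}\label{l6}
Let $F$ be real, independent of $m_b$, and supported in $I(\beta')$ for some
fixed $\beta'>0$. Suppose that $|F(b)-F(c)|\leq\Lambda|b-c|$. There is a
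quantity $q_t(F)$, linear in $F$, such that $|q_t(F)|\leq\Lambda n^{-2+}$ and
\[
\Bigl|\frac d{dt}\bigl(\la F\ra_t-q_t(F)\bigr)-\la\LL F\ra_t\Bigr|
\leq\Lambda\bigl(n^{-11/2+}+n^{-5+}\la\sigma t\ra^{-3}\bigr)\qquad(t\geq0).
\]
\end{lemma}

\begin{proof}
The condition on the support implies $\|F\|_\infty\leq Cn\Lambda$. For a
matrix $M$ we write $[M]=\sum M_{bc}|u_b\ra\la u_c|$. Let $O=[F]$. Up to a
negligible term,
\begin{equation}\label{dO}
\frac d{dt}\la F\ra_t=s_\sigma\la\psi_t,i[\vartheta x^2,O]\psi_t\ra
+2\Re\sum_\nu\la i[D_\nu,O]\psi_t,a(g_\nu)\psi_t\ra .
\end{equation}
We use repeatedly that the commutator of $F$ with a banded matrix of size $M$
is banded of size $\Lambda M$.

Consider first $\nu=(\alpha,\mu)$, and put $j=|\alpha|$. By lemma
\ref{l3}~(c),
\[
i[D_\nu,O]=i[h,Z]+O(\Lambda n^{2j-1+}),
\]
where $Z$ is a real multiple of
$i\sum_bF(b)(|z_b\ra\la u_b|-|u_b\ra\la z_b|)$. By \eqref{f1} the error
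contributes at most $\Lambda n^{-6+}$ to \eqref{dO}. By \eqref{schur}, $Z$
maps $L^2(\R^3)\otimes\F_h$ into the form domain of $h$ with norm at most
$\Lambda n^{2j+1+}$. Taking expectations in $\psi_t$, we have
\[
\la i[h,Z]\phi(g_\nu)\ra=\frac d{dt}\la Z\phi(g_\nu)\ra
-\la Z\phi(i|k|g_\nu)\ra-\la i[W,Z\phi(g_\nu)]\ra .
\]
By \eqref{f1}, $|\la Z\phi(g_\nu)\ra|\leq\Lambda n^{-3+}$, and we put this
term into $q_t(F)$. The other two terms are bounded by $\Lambda n^{-7+}$. In
the last one we let one field operator act on each side and use that
$D_{\nu'}Z$ is bounded.

For the dipole terms, lemma \ref{l3}~(b) gives
\[
i[D_\mu,O]=[T^\mu]+O(\Lambda n^{1+}),\qquad
T^\mu_{bc}=ie\,(x_\mu)_{bc}\,(F(c)-F(b)).
\]
The error contributes at most $\Lambda n^{-6+}$. The operator $[T^\mu]$ is
$O(\Lambda n^2)$ on the form domain. We may therefore replace
$a(g_\mu)\psi_t$ by $-iB_\mu\psi_t$ with the help of \eqref{f3}. Then we
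expand $B_\mu^\star u_c$ by lemma \ref{l3}~(a), (b), and we treat the first
term of \eqref{dO} by lemma \ref{l3}~(b). Up to an error
$\Lambda(n^{-6+}+n^{-5+}\la\sigma t\ra^{-3})$, these terms add up to
$\la\psi_t,[M+M^\star]\psi_t\ra$, where
\[
M_{bd}=\tfrac i2s_\sigma(x^2)_{bd}(F(d)-F(b))
+e^2\sum_cx_{bc}\cdot x_{cd}\,(F(c)-F(b))\,\hat{\mathcal C}(E_d-E_c).
\]
By \eqref{rates}, the diagonal of $M+M^\star$ is
$\LL F+O(\Lambda n^{-11/2+})$.

The matrix $M$ is rotation invariant and banded of size $\Lambda n^{-5+}$.
Its off-diagonal entries therefore connect only levels with
$|E_b-E_d|\geq cn^{-3}$. So the off-diagonal part of $[M+M^\star]$ is
$i[h,[Z']]$ up to a negligible term, with $Z'$ banded of size
$\Lambda n^{-2+}$. By \eqref{Wb} its expectation is
$\frac d{dt}\la\psi_t,[Z']\psi_t\ra+O(\Lambda n^{-6+})$. We add
$\la\psi_t,[Z']\psi_t\ra$ to $q_t(F)$.
\end{proof}

We also use this lemma for functions $F_t$ depending on time. By linearity,
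this adds $\la\partial_tF_t\ra_t-q_t(\partial_tF_t)$ to the derivative.

\subsection{Proof of (i) of theorem \ref{t2}.}

Let $\omega(b)\in[0,1]$ be a cutoff function on the levels, independent of
$m_b$. We choose it supported in $I(\beta/2)$, with $\omega(a)=1$ and with
Lipschitz constant $O(1/n)$. Let $|F|\leq1$ and $t_1\leq Tn^5$, and put
$F_t=\omega\,\ee^{(t_1-t)\LL}F$. Then $\Lambda\leq2$. By \eqref{mom}, on $I$,
\[
\partial_tF_t=O(n^{-5}),\qquad \partial_tF_t+\LL F_t=O(n^{-6}).
\]
Lemma \ref{l6} gives
\begin{equation}\label{tv}
|\la\omega F\ra_{t_1}-(\ee^{t_1\LL}F)(a)|\leq n^{-1/2+}.
\end{equation}
The choice $F=1$ shows that $\omega$ can be omitted in \eqref{tv}. Together
with lemma \ref{l3}~(a), it also shows that
\[
\Bigl\|\psi_{t_1}-\sum_bf_b\otimes\Phi_\sigma\otimes\xi_b(t_1)\Bigr\|
\leq n^{-1/4+}.
\]

In our representation,
$w_t(n',\ell')=\|\Pi_{n'\ell'}\ee^{ix\cdot P_s}\ee^{-itH}\Psi_a\|^2$. By
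\eqref{f2},
\[
\|(\ee^{ix\cdot P_s}-1)\vartheta_1\psi_{t_1}\|^2\leq
Cn^2\la\psi_{t_1},H_s\psi_{t_1}\ra\leq n^{-1+}.
\]
With lemma \ref{l5} we conclude that
$|\sum Fw_{t_1}-\la F\ra_{t_1}|\leq n^{-1/4+}$. Taking the supremum over $F$
in \eqref{tv} proves (i).\qed

\subsection{Proof of (ii) of theorem \ref{t2}.}

The first step is Heisenberg's form of the correspondence principle.

\begin{lemma}\label{l7}
Suppose that $(n_b/n,\ell_b/n)\to(N,L)$ with $0<L\leq N$. Then
$n^5\sum_c\mathsf A(b,c)\,(n_c-n_b,\ell_c-\ell_b)$ converges to the vector
field in \eqref{ode}.
\end{lemma}

\begin{proof}
Let $x_1+ix_2=\sum_jz_j\ee^{ij\omega\tau}$ be a positively oriented Kepler
orbit with mass $m_*$ and actions $N$, $L$. Its frequency is
$\omega=m_*\gamma^2/N^3$. Put $x(t)=\ee^{ith_*}x\ee^{-ith_*}$, and let
$\mathbf L=x\wedge P$.

In the variable $x/n^2$, the operator $n^2h_*$ is semiclassical with
parameter $1/n$. By (P2) and (P3) the potential may be smoothed near the
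origin. Every semiclassical measure of the $f_b$ is invariant under the
Kepler flow and is carried by the orbits with actions $N$, $L$. All these
orbits are congruent. Egorov's theorem (see \cite{Zw}) therefore gives, for
each fixed $\tau$,
\begin{align*}
n^{-4}\la f_b,x(n^3\tau)\cdot xf_b\ra&\to\sum_j|z_j|^2\cos(j\omega\tau),\\
(2\ell_bn^4)^{-1}\la f_b,x(n^3\tau)\cdot[x,\mathbf L^2]f_b\ra
&\to i\sum_j|z_j|^2\sin(j\omega\tau).
\end{align*}
We expand the left hand sides in the $f_c$. Only $\ell_c=\ell_b\pm1$ occurs,
and the coefficients are banded. Comparing Fourier coefficients, we find
\[
n^{-4}\sum_{m_c}|\la f_c,xf_b\ra|^2\to\tfrac12|z_j|^2
\quad\text{for }(n_c-n_b,\ell_c-\ell_b)=\pm(j,1).
\]
By \eqref{mom} the limit in the lemma is thus
\[
-\tfrac23e^2\Bigl(\omega^3\sum_jj^4|z_j|^2,\ \omega^3\sum_jj^3|z_j|^2\Bigr)
=-\tfrac23e^2\Bigl(\omega^{-1}\overline{|\ddot x|^2},\
\overline{|\dot x\wedge\ddot x|}\Bigr),
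\]
where the bar denotes the average over one period. It remains to insert
$|\ddot x|=\gamma/(m_*r^2)$, $|\dot x\wedge\ddot x|=\gamma L/(m_*^2r^3)$, and
the Kepler averages
\[
\overline{r^{-3}}=\frac{(m_*\gamma)^3}{N^3L^3},\qquad
\overline{r^{-4}}=\frac{(m_*\gamma)^4(3N^2-L^2)}{2N^5L^5}.\qedhere
\]
\end{proof}

Fix $s_1<s_*$ and a small $\varepsilon>0$, and put $t_1=s_1n^6$. Let $G$ be a
smooth function with values in $[0,1]$, equal to $1$ at $(N(s_1),L(s_1))$ and
supported within distance $\varepsilon$ of this point. Let $G_s$ be the
composition of $G$ with the flow of \eqref{ode} at time $s_1-s$. For
$0\leq s\leq s_1$ the supports of the $G_s$ stay in a compact subset of
$\{N>0,\ L>0\}$. We apply lemma \ref{l6} to
\[
F_t(b)=G_{t/n^6}(n_b/n,\ell_b/n).
\]
Now $\Lambda=O(1/n)$. By Taylor's formula, \eqref{mom} and lemma \ref{l7},
$\partial_tF_t+\LL F_t=o(n^{-6})$ uniformly on $I$. The errors in lemma
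\ref{l6} integrate to at most $n^{-1/2+}$. Hence
\[
\la F_{t_1}\ra_{t_1}=F_0(a)+o(1)\to1 .
\]

By lemmas \ref{l3} and \ref{l5}, $\ee^{-it_1H}\Psi_a$ is therefore within
$o(1)$ of $\sum_bf_b\otimes\Phi_\sigma\otimes\xi_b$, where $b$ runs over the
support of $F_{t_1}$. By \eqref{f2} we may also restrict to
$|P_s|\leq n^{-3/2}$. For $|q|\leq n^{-3/2}$, conjugation with
$\ee^{ix\cdot q}$ changes $n^2h_*$ and $n^{-2}\mathbf L^2$ by elements of
$n^{-1/2}\D$. These are $O(n^{-1/2})$ on the span of the $f_b$, by (P1) and
(P3).

Thus $\ee^{ix\cdot P_s}\ee^{-it_1H}\Psi_a$ is within $o(1)$ of a joint
approximate eigenvector of the commuting operators $n^2h_*$ and
$n^{-2}\mathbf L^2$. The approximate eigenvalues are
$-m_*\gamma^2/(2N(s_1)^2)$ and $L(s_1)^2$, and the error is
$O(\varepsilon)+o(1)$. Since $\varepsilon$ is arbitrary, (ii) follows.\qed

\subsection{Proof of corollary \ref{c1}.}

For $L_0=1$ the solution of \eqref{ode} is $N=L=(1-6\mathsf bs)^{1/6}$, and
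$r(t)=n^2N^2/(m_*\gamma)$. For a normalized function in the range of
$\Pi_{n'\ell'}$, the expectation of
\[
\frac{\ell'(\ell'+1)}{2m_*|x|^2}-\frac\gamma{|x|}
\]
is at most $-m_*\gamma^2/(2n'^2)$. If $n'/n$ and $\ell'/n$ tend to $N$, this
exceeds the minimum of the displayed function by $o(n^{-2})$. The minimum is
attained only at $|x|=\ell'(\ell'+1)/(m_*\gamma)$. The same argument applies
to superpositions of such levels, since $h_*$, $\mathbf L^2$ and $|x|$
preserve each sector $\ell'$. The corollary now follows from theorem
\ref{t2}~(ii), because $\ee^{ix\cdot\Pp}$ commutes with $|x|$.\qed

\end{document}
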